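\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rmq}{Remark}

\begin{document}
\title[Bochner--Riesz means and gallery modes]{Bochner--Riesz means in a planar domain with an inflection point and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical index for Bochner--Riesz summability of Dirichlet eigenfunction expansions in a class of smooth planar domains. In $L^p$ it equals $\max(\frac23|\frac12-\frac1p|,\,2|\frac12-\frac1p|-\frac12)$, so that in $L^4$ it is $\frac16$ instead of $0$. Hence the Carleson--Sj\"olin theorem does not extend to domains, and the range of summability that follows from the Smith--Sogge estimates is optimal for every $p$, up to its endpoint. The obstruction is a whispering gallery mode which leaves the boundary at an inflection point and spreads over a set of unit size in logarithmic time. The method also shows that the Euclidean index fails in every noncircular ellipse, and it gives the exact index on every closed hyperbolic manifold.
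\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian manifold of dimension $d\ge2$, for instance the closure of a smooth bounded domain. Let $P=\sqrt{-\Delta}$, with the Dirichlet condition if $\partial M\ne\emptyset$. The Bochner--Riesz means of order $\delta\ge0$ and their critical index are
\[
S_R^\delta=\Big(1-\frac{P^2}{R^2}\Big)_+^\delta,\qquad
\delta_M(p)=\inf\Big\{\delta\ge0:\ \sup_{R>0}\|S_R^\delta\|_{L^p\to L^p}<\infty\Big\}.
\]
This index is the threshold for summability of eigenfunction expansions in $L^p$. Throughout, $\nu=|\frac12-\frac1p|$.

In $\R^d$, Herz \cite{He} showed that $\delta\ge\max(d\nu-\frac12,0)$ is necessary. The transplantation theorem of Mityagin and Kenig--Stanton--Tomas \cite{KST} carries this condition over to $M$:
\begin{equation}\label{herz}
\delta_M(p)\ge\max(d\nu-\tfrac12,0).
\end{equation}
The Bochner--Riesz conjecture asserts that the right hand side is the critical index in $\R^d$. For $d=2$ this is the theorem of Carleson and Sj\"olin \cite{CS}. For $d\ge3$ it is implied by the local smoothing conjecture, a proof of which has recently been announced (see the account in \cite{Wa}). We are concerned with the corresponding question on $M$: does equality hold in \eqref{herz}?

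Without boundary, Sogge proved equality for all $p$ on the sphere $\mathbb S^2$ \cite{So86}, and for $\nu\ge\frac1{d+1}$ on every closed manifold \cite{So87}. The restriction on $\nu$ comes from the contribution of the wave flow at times $|t|\gtrsim1$, which is estimated through $L^2$ by spectral cluster bounds \cite{So88}. Interpolation then gives
\begin{equation}\label{upclosed}
\delta_M(p)\le\max\Big(\frac{d-1}2\nu,\ d\nu-\frac12\Big).
\end{equation}
For $d\ge3$, Minicozzi and Sogge \cite{MS} found metrics for which the related short time oscillatory integral estimates fail in part of the Euclidean range. Their obstruction occurs neither on surfaces nor in constant curvature. A failure of the Euclidean index is also known for Hermite expansions \cite{LR}.

With a boundary, spectral clusters can be larger. Grieser \cite{Gr} observed that the whispering gallery modes of the disk, which live at distance $\lambda^{-2/3}$ from the boundary at frequency $\lambda$, violate Sogge's bounds for $2<p<8$. Smith and Sogge \cite{SS} proved that nothing worse happens on a compact surface with boundary. By the argument of \cite{So87,So02} (see also \cite{COSY}), such a surface satisfies
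\begin{equation}\label{upbdry}
\delta_M(p)\le\max\Big(\frac23\nu,\ 2\nu-\frac12\Big).
\end{equation}
Thus equality holds in \eqref{herz} for $p\ge8$. To our knowledge, it was not known whether \eqref{upbdry} can be improved for $2<p<8$, or whether \eqref{upclosed} can be improved on all closed surfaces for $2<p<6$. Concentrated eigenfunctions do not decide this. They bound $L^2\to L^p$ norms from below, whereas the problem concerns $L^p\to L^p$ norms. For example, $\mathbb S^2$ saturates Sogge's cluster bounds and still has the Euclidean index.

We show that neither \eqref{upclosed} nor \eqref{upbdry} can be improved. Let $\Omega\subset\R^2$ be a smooth bounded domain, and let $\kappa$ be the curvature of $\partial\Omega$, positive where $\Omega$ is convex. Call a chord \emph{dispersing} if its interior lies in $\Omega$ and if, at both ends, it is transversal to $\partial\Omega$ and $\kappa<0$. We make the following assumption.

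\smallskip
\noindent\textbf{(H)} There is $O\in\partial\Omega$ with $\kappa(O)=0$ and $\kappa'(O)\neq0$, such that the billiard trajectory issued from $O$, along the tangent half-line that enters $\Omega$, has reflection points $O_1,O_2,\dots$ with the following properties: $(O,O_1)\subset\Omega$, and the chords $[O_j,O_{j+1}]$, $j\ge1$, belong to a compact set of dispersing chords.

\begin{thm}\label{main}
If $\Omega$ satisfies {\rm(H)}, then for all $1\le p\le\infty$,
\[
\delta_\Omega(p)=\max\Big(\frac23\nu,\ 2\nu-\frac12\Big).
\]
There exist smooth, bounded, simply connected domains satisfying {\rm(H)}.
\end{thm}

In particular, for each $\delta<\frac16$ there is $f\in L^4(\Omega)$ such that $S_R^\delta f$ diverges in $L^4$. In the plane, every $\delta>0$ gives convergence.

Gallery modes also appear in the analysis by Ivanovici \cite{Iv} of the Schr\"odinger flow in the Friedlander model, which continues \cite{ILP}. There the flow has two descriptions. Very close to the boundary it is a short sum of gallery modes, given by Airy functions, and the first modes already cause a loss. Further away it is a sum over reflections. Similar descriptions apply here to two stages in the life of a single wave. While the boundary is convex, the wave is a finite sum of gallery modes. Where the curvature vanishes, it leaves the boundary with angular aperture $\lambda^{-2/5}$. It is then a sum of $O(\log\lambda)$ reflected waves, whose width grows to unit size. Riesz means can detect times of order $\log\lambda$ at a logarithmic cost. The concentration of the gallery mode therefore becomes a lower bound for an $L^p\to L^p$ norm.

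In \cite{Iv} the two descriptions are linked by a Poisson formula, which is not available when the curvature changes sign. We link our two stages through the parabolic equation introduced by Popov \cite{Po} for an inflection point. Its scattering theory is due to Babich--Smyshlyaev \cite{BS} and Smyshlyaev--Kamotski \cite{SK}. We prove directly the weak statement that we need, and transfer it to the wave equation by a flux estimate. The gallery ansatz with variable curvature is classical \cite{BB}, and our reflected waves are of the type used by Ikawa \cite{Ik}. The spreading of wave packets in logarithmic time is familiar in quantum chaos, see for instance \cite{FND}.

Spreading alone already rules out the Euclidean index in a strictly convex domain.

\begin{thm}\label{ellipse}
If $\Omega$ is the interior of an ellipse which is not a circle, then $\delta_\Omega(p)\ge\nu/2$. Hence \eqref{herz} is strict for $2<p<6$.
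\end{thm}

Without boundary, it gives the exact index in every dimension.

\begin{thm}\label{hyp}
If $M$ is a closed manifold of constant curvature $-1$ and dimension $d\ge2$, then for all $1\le p\le\infty$,
\[
\delta_M(p)=\max\Big(\frac{d-1}2\nu,\ d\nu-\frac12\Big).
\]
\end{thm}

\begin{rmq}
We make no claim about boundedness at $\delta=\delta_M(p)$, and we do not determine the exact index of the ellipse.
\end{rmq}

In what follows $\lambda$ is a large frequency, and the constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $\lambda$. We write $\Box=\Delta-\partial_t^2$, and $\|\cdot\|$ denotes the $L^2$ norm in the space variables. By duality we assume $p\ge2$.

\section{Riesz means and the wave flow: spectral analysis and reductions}

\subsection{Upper bounds}
We use the spectral cluster estimates
\begin{equation}\label{cluster}
\|\mathbf 1_{[k,k+1]}(P)\|_{L^{p'}\to L^2}\lesssim(1+k)^{d\nu-1/2},\qquad p_c\le p\le\infty .
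\end{equation}
They hold with $p_c=\frac{2(d+1)}{d-1}$ on closed manifolds \cite{So88}, and with $p_c=8$ on compact surfaces with boundary \cite{SS}. For completeness we recall the known argument which leads to the upper bounds.

\begin{lemma}\label{upper}
The bounds \eqref{upclosed} and \eqref{upbdry} hold.
\end{lemma}

\begin{proof}
Let $\delta>0$ and $R\ge1$. A dyadic decomposition of the Fourier transform gives $(1-x^2)_+^\delta=\sum_{j\ge0}m_j(x)$, where $m_j$ is even, $\widehat m_j$ is supported in $[-2^j,2^j]$, and
\[
|m_j(x)|\le C_N2^{-j\delta}\big(1+2^j|1-|x||\big)^{-N}.
\]
Let $p\ge p_c$, $\sigma=d\nu-\frac12$ and $r=\min(1,2^j/R)$. By \eqref{cluster} and orthogonality,
\[
\|m_j(P/R)\|_{L^{p'}\to L^2}\lesssim2^{-j\delta}R^\sigma r^{-1/2}.
\]
By finite speed of propagation, the kernel of $m_j(P/R)$ is supported within distance $O(r)$ of the diagonal. H\"older's inequality on balls of radius $r$ gives
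\[
\|m_j(P/R)\|_{L^{p'}\to L^{p'}}\lesssim2^{-j\delta}R^\sigma r^{d\nu-1/2}\le2^{-j(\delta-\sigma)},
\]
which is summable for $\delta>\sigma$. For $2\le p\le p_c$, interpolate the case $p=p_c$ with the bound $2^{-j\delta}$ on $L^2$.
\end{proof}

\subsection{A criterion for lower bounds}
A \emph{test wave} is a function $v(t)=e^{-itP}g$, where $\|g\|\le2$ and $g$ is spectrally supported in $[\lambda/2,2\lambda]$. With $\partial_n$ the outer normal derivative, set
\[
\cR(u,v)=\int_{t_0}^{t_1}\Big(\int_M\Box u\,\bar v+\int_{\partial M}u\,\partial_n\bar v\Big)dt .
\]

\begin{prop}\label{crit}
Suppose that for every large $\lambda$ there is $u\in C^\infty([t_0,t_1]\times M)$, with $t_1-t_0\lesssim\log\lambda$, such that $f_j=u(t_j)$ satisfy:
\begin{enumerate}
\item[(a)] $\|(\partial_t+i\lambda)u(t_j)\|\lesssim1$ for $j=0,1$, and $\|f_1\|_{L^\infty}\lesssim1$;
\item[(b)] $f_0|_{\partial M}=0$, $\ 0.9\le\|f_0\|\le1.1$, $\ \|(\Delta+\lambda^2)f_0\|\lesssim\lambda$, and $\|f_0\|_{L^{p'}}\lesssim\lambda^{-\gamma}$;
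\item[(c)] $|\cR(u,v)|\le\lambda$ for every test wave $v$.
\end{enumerate}
Then $\delta_M(p)\ge\gamma$.
\end{prop}

\begin{proof}
Assume that $S_R^\delta$ is uniformly bounded on $L^p$, hence on $L^{p'}$. Put $Q=(P^2-\lambda^2)/\lambda$, and fix $A\ge1$ and an integer $k>\delta+1$. We claim that
\begin{equation}\label{mult}
\|\mu(Q)\|_{L^{p'}\to L^{p'}}\lesssim\lambda^\delta\|\mu\|_{C^k},\qquad\mu\in C_0^\infty(-2A,2A).
\end{equation}
By Taylor's formula and the beta integral,
\[
\mu(x)=\int(y-x)_+^\delta\,\mu_\delta(y)\,dy,\qquad
\mu_\delta(y)=c_{k,\delta}\int_y^\infty(z-y)^{k-\delta-2}\mu^{(k)}(z)\,dz .
\]
The function $\mu_\delta$ vanishes for $y\ge2A$. For $y\le-4A$, integration by parts gives $|\mu_\delta(y)|\lesssim|y|^{-\delta-2}\|\mu\|_{L^\infty}$. Hence $\|\mu_\delta\|_{L^1}\lesssim\|\mu\|_{C^k}$. Moreover $(y-Q)_+^\delta=(\lambda+y)^\delta S^\delta_{\sqrt{\lambda^2+\lambda y}}$ if $y>-\lambda$, and this operator is zero if $y<-\lambda$. This proves \eqref{mult}.

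Let $\psi\in C_0^\infty(-2,2)$, with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. By (b), $\|Qf_0\|\lesssim1$. We can therefore fix $A$ so that $\langle f_0,\psi(Q/A)f_0\rangle\ge0.8$. The function $v(t)=e^{-i(t-t_0)P}\psi(Q/A)f_0$ is a test wave, and Green's formula gives
\[
\Big[\langle u,\partial_tv\rangle-\langle\partial_tu,v\rangle\Big]_{t_0}^{t_1}=\cR(u,v).
\]
By (a), and because $\|(P-\lambda)v\|\lesssim1$, the bracket equals $2i\lambda\langle u,v\rangle+O(1)$ at $t_0$ and $t_1$. So (c) implies $|\langle f_1,v(t_1)\rangle|\ge\frac14$ for large $\lambda$.

Now $v(t_1)=\mu(Q)f_0$ with $\mu(y)=\psi(y/A)e^{-i(t_1-t_0)\sqrt{\lambda^2+\lambda y}}$, and $\|\mu\|_{C^k}\lesssim(\log\lambda)^k$. By \eqref{mult},
\[
\tfrac14\le\|f_1\|_{L^p}\|\mu(Q)f_0\|_{L^{p'}}\lesssim\lambda^{\delta-\gamma}(\log\lambda)^k .
\]
Letting $\lambda\to\infty$ gives $\delta\ge\gamma$.
\end{proof}

\subsection{Spectral analysis near the inflection point}
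From now until the end of Section \ref{proofs}, $\Omega$ satisfies (H). Let $s$ be the arclength from $O$, and let $x$ be the distance to $\partial\Omega$. Similarities do not change $\delta_\Omega(p)$. We may thus assume that $O=0$, that the inner normal at $O$ is $(0,1)$, that $s$ increases in the direction $(1,0)$, and that
\[
\kappa(s)=-s+O(s^2).
\]
Fix a small $s_0>0$ such that $(s,x)$ are coordinates for $|s|,x<4s_0$, and $|\kappa(s)|\sim|s|$ there. With $q=1-\kappa(s)x$, the area element is $q\,ds\,dx$ and
\begin{equation}\label{lap}
\Delta=\partial_x^2-\frac\kappa q\,\partial_x+\frac1{q^2}\,\partial_s^2+\frac{\kappa'x}{q^3}\,\partial_s .
\end{equation}

Fix $\chi\in C_0^\infty(-c_1,c_1)$ with $\|\chi\|=1$, where $10c_1$ is smaller than $s_0$ and than the length of every chord of the trajectory in (H). Fix $b\in C_0^\infty(1,2)$ with $\|b\|=1$. Set
\[
h(z)=e^{i\lambda z}\chi(z),\qquad\ell=\lambda^{-1/5},\qquad s=\ell Z,\qquad x=\ell^3X,\qquad k(Z)=\kappa(\ell Z)/\ell .
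\]
Let $\beta\in C_0^\infty(-s_0,s_0)$ equal $1$ near $0$. To a function $W(Z,X)$ we associate the pulse
\[
[W](t,s,x)=h(s-t)\,\beta(x)\,\ell^{-3/2}\,W(s/\ell,x/\ell^3).
\]

\begin{lemma}\label{parab}
Suppose that, for $Z$ in some interval on which $|s|\le2s_0$,
\begin{equation}\label{symb}
\|X^l\partial_Z^m\partial_X^nW(Z)\|_{L^2(\R_+)}\le C_{lmn}\,\ell^{-2m/3-n/3}\quad\text{for all }l,m,n .
\end{equation}
Then in the corresponding region, uniformly in $t$,
\[
\Box[W]=2\lambda\ell^{-1}\big[(i\partial_Z+\tfrac12\partial_X^2-kX)W\big]+O_{L^2}(\lambda^{4/5}).
\]
\end{lemma}

\begin{proof}
Let $w=\ell^{-3/2}W(s/\ell,x/\ell^3)$. By \eqref{symb}, the operators $x$, $\partial_s$, $\partial_x$ cost at most $\lambda^{-3/5}$, $\lambda^{1/3}$, $\lambda^{2/3}$ in $L^2_x$. In particular, derivatives of $\beta$ contribute $O(\lambda^{-\infty})$. By \eqref{lap} and $q^{-2}=1+2\kappa x+O(x^2)$,
\[
\Box(hw)=h\,(2i\lambda w_s+w_{xx}-2\lambda^2\kappa xw)
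+O\big((\lambda^2x^2+\lambda x)|w|+(1+\lambda x)|w_s|+|w_x|+|w_{ss}|\big).
\]
The remainder is $O(\lambda^{4/5})$ in $L^2$. Since $\lambda\ell^5=1$, the first term is the stated one.
\end{proof}

For bounded $Z$ we have $k=-Z+O(\ell)$, which leads to Popov's operator
\[
\cL=i\partial_Z+\tfrac12\partial_X^2+ZX,\qquad X>0 .
\]
We use one family of approximate solutions on each side of $Z=0$.

\smallskip
\noindent\emph{Gallery modes.} Let $-\omega_j$ be the zeros of the Airy function. The Dirichlet operator $H_0=-\frac12\partial_Y^2+Y$ on $\R_+$ has an orthonormal basis of eigenfunctions $e_j$, proportional to $\mathrm{Ai}(2^{1/3}Y-\omega_j)$, with eigenvalues $E_j=2^{-1/3}\omega_j\to\infty$. Up to scaling, these are the modes of \cite[Section 2.1]{Iv}.

For a smooth function $L(Z)>0$, the lens transform
\[
(\cT_LV)(Z,X)=L^{-1/2}e^{iL'X^2/(2L)}\,V(Z,X/L)
\]
is unitary for each $Z$. A direct computation gives
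\begin{equation}\label{lens}
(i\partial_Z+\tfrac12\partial_X^2-kX)\cT_LV=\cT_L\Big(i\partial_ZV-L^{-2}\big(-\tfrac12\partial_Y^2+kL^3Y+\tfrac12L^3L''Y^2\big)V\Big).
\end{equation}
For $-2s_0/\ell\le Z\le-1$ take $L=k^{-1/3}$, so that $|L^{(m)}|\lesssim|Z|^{-1/3-m}$. Given $a_1,\dots,a_K$ with $\sum|a_j|^2\le1$, set
\[
W_-^\ell=\cT_LV,\qquad V=\sum_{j\le K}a_je^{-iE_j\Theta(Z)}e_j,\qquad\Theta(Z)=\int_{-1}^ZL^{-2}.
\]
Then $W_-^\ell$ vanishes at $X=0$ and satisfies \eqref{symb}. By \eqref{lens},
\begin{equation}\label{galres}
(i\partial_Z+\tfrac12\partial_X^2-kX)W_-^\ell=-\tfrac12LL''\,\cT_L(Y^2V),
\qquad\|LL''\,Y^2V\|\le C_K|Z|^{-8/3},
\end{equation}
where $C_K$ is independent of $\ell$ and of the $a_j$. We write $W_-$ for the function obtained in the same way from $k=-Z$. It is defined for all $Z\le-1$ and satisfies $\|\cL W_-\|\le C_K|Z|^{-8/3}$. On compact $Z$-intervals, $W_-^\ell-W_-=O_{L^2}(\ell)$.

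\smallskip
\noindent\emph{Outgoing waves.} For $Z\ge1$ put $\widetilde X=X-Z^3/6$ and
\[
W_+=Z^{-1/2}\,b(\widetilde X/Z)\,\exp i\Big(\frac{\widetilde X^2}{2Z}+\frac{XZ^2}2-\frac{Z^5}{40}\Big).
\]
This function vanishes near $X=0$ and has norm $1$. Conjugation by $e^{i(XZ^2/2-Z^5/40)}$ turns $\cL$ into $i\partial_Z+\frac12\partial_{\widetilde X}^2$ in the variables $(Z,\widetilde X)$. It follows that
\begin{equation}\label{outres}
\|\cL W_+(Z)\|=\tfrac12\|b''\|\,Z^{-2}.
\end{equation}

\section{From a gallery mode to a wave of unit size}

We construct a function $u$ to which Proposition \ref{crit} applies with $\gamma=\frac23\nu$. There are three regimes: the gallery regime $Z\ll-1$, the transition $|Z|\lesssim1$, and the reflected regime. The construction rests on three propositions, whose proofs are postponed to Section \ref{proofs}. The first connects the two families above.

\begin{prop}\label{inner}
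Let $0<\eta<\frac1{20}$. There exist $K$, coefficients $a_j$ with $1-\eta\le(\sum|a_j|^2)^{1/2}\le1$, a number $Z_0\ge1$, and a smooth function $W$ on $\R\times[0,\infty)$, with the following properties. The function $W$ vanishes at $X=0$. It decays rapidly in $X$, together with all its derivatives, locally uniformly in $Z$. Finally,
\[
W=W_\pm\ \text{ for }\pm Z\ge Z_0,\qquad\int_\R\|\cL W(Z)\|\,dZ\le\eta .
\]
\end{prop}

The second continues the outgoing wave as a sum over reflections. Let $(r,\varphi)$ be polar coordinates at $O$, and let $\theta=\ell^2=\lambda^{-2/5}$. On the rays from $O$ with $\theta\le\varphi\le2\theta$, up to their first reflection, define
\[
U_0=h(r-t)\,(\theta r)^{-1/2}\,b(\varphi/\theta).
\]
We have the exact identity
\begin{equation}\label{sph}
\Box U_0=h(r-t)\,(\theta r)^{-1/2}\,r^{-2}\big(\theta^{-2}b''+\tfrac14b\big)(\varphi/\theta).
\end{equation}

\begin{prop}\label{refl}
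There exist $n,t_1\lesssim\log\lambda$ and smooth functions $U_1,\dots,U_n$ on $(-\infty,t_1]\times\overline\Omega$, vanishing for $t\le0$, such that $\sum_{j=0}^nU_j=0$ on $\partial\Omega\setminus\{O\}$ and
\[
\sum_{j=1}^n\|\Box U_j(t)\|\lesssim\lambda^{4/5}.
\]
At time $t_1$, only $U_n$ is nonzero, and $|U_n|+|(\partial_t+i\lambda)U_n|\lesssim1$.
\end{prop}

The remainder produced in the transition regime is concentrated on an interval of length $\ell$ in $s$, and it lasts for a time of order $1$. The energy inequality is too weak to control it. We use instead the following bound on the flux through $\{s=\text{const}\}$. Let $\mathcal Q=\{|s|\le2s_0,\ 0\le x\le2s_0\}$.

\begin{prop}\label{flux}
Let $\rho\ge0$ be smooth on $\R$, with $\int\rho\le\eta_1$ and $\rho+|\rho'|\lesssim\lambda^{2/5}$. For every test wave $v$ and every interval $I$ of length at most $1$,
\[
\int_I\int_{\mathcal Q}\rho(s)\,|\partial_sv|^2\le C\eta_1\lambda^2+O(\lambda^{7/5}),
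\]
where $C$ depends only on $\Omega$ and $s_0$.
\end{prop}

\subsection{The parametrix}
Let $\eta$ be a small number, to be fixed later, and apply Proposition \ref{inner}. In this section $C$ denotes constants independent of $\eta$ and $\lambda$, while the constants in $O(\cdot)$ and $\lesssim$ may depend on $\eta$. We increase $Z_0$ so that
\begin{equation}\label{tails}
\int_{Z_0}^\infty\big(C_KZ^{-8/3}+Z^{-2}\big)\,dZ\le\eta .
\end{equation}
Let $\zeta_-+\zeta_0+\zeta_+=1$ be a smooth partition of unity in $Z$, where $\zeta_0$ is supported in $|Z|\le Z_0+1$ and $\zeta_\pm$ in $\pm Z\ge Z_0$. We extend $\zeta_+$ by $1$ along the rest of the support of $U_0$. With $t_0=-s_0$, define on $[t_0,t_1]\times\overline\Omega$
\begin{equation}\label{param}
u=\zeta_-[W_-^\ell]+\zeta_0[W]+\zeta_+U_0+\sum_{j=1}^nU_j .
\end{equation}
Since $t\ge-s_0$, the first term is supported in $s\ge-1.1s_0$. The function $u$ is smooth and vanishes on $\partial\Omega$.

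\subsection{Estimates for the remainder}
Let $\beta_1(s)$ be a cutoff equal to $1$ for $s\le s_0$ and to $0$ for $s\ge2s_0$. We extend it by $0$ along the rest of the support of $U_0$. Set
\[
F=\lambda\ell^{-1}\Big(-\zeta_-\big[LL''\,\cT_L(Y^2V)\big]+2\zeta_0[\cL W]\Big)+\beta_1\zeta_+\Box U_0 .
\]
This function is supported in $[-s_0,3s_0]\times\mathcal Q$.

\begin{lemma}\label{rem1}
We have $\int_{t_0}^{t_1}\|\Box u-F\|\,dt\lesssim\lambda^{9/10}$.
\end{lemma}

\begin{proof}
The waves $U_j$ with $j\ge1$ contribute $O(\lambda^{4/5}\log\lambda)$, by Proposition \ref{refl}. The remaining terms live on a bounded time interval, and we estimate them at fixed $t$.

The term $(1-\beta_1)\Box U_0$ is $O_{L^2}(\lambda^{4/5})$ by \eqref{sph}. The remainders from Lemma \ref{parab} satisfy the same bound. Replacing $k$ by $-Z$ on the support of $\zeta_0$ costs $\lambda\ell^{-1}\cdot\ell\cdot\ell^{1/2}=\lambda^{9/10}$, because this support has length $O(\ell)$ in $s$. By \eqref{galres}, it remains to bound the commutators
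\begin{equation}\label{comm}
[\Delta,\zeta_+]\big(U_0-[W_+]\big)\qquad\text{and}\qquad[\Delta,\zeta_-]\big([W_-^\ell]-[W_-]\big).
\end{equation}

The tangent to $\partial\Omega$ makes the angle $-s^2/2+O(s^3)$ with the first axis. For bounded $Z$ and $X$, the Cartesian coordinates of the point $(s,x)$ are therefore
\[
y_1=s-\frac{s^5}{40}+\frac{xs^2}2+O(\ell^6),\qquad y_2=x-\frac{s^3}6+O(\ell^4).
\]
For $Z_0\le Z\le Z_0+1$ and bounded $X$, this gives
\[
\lambda(r-s)=\frac{\widetilde X^2}{2Z}+\frac{XZ^2}2-\frac{Z^5}{40}+O(\ell),\qquad
\frac\varphi\theta=\frac{\widetilde X}Z+O(\ell),\qquad
\theta r=\ell^3Z\,(1+O(\ell)).
\]
In this range of $Z$, both $U_0$ and $[W_+]$ are supported where $X$ is bounded. Hence both differences in \eqref{comm} are $O(\ell)$ in $L^2_x$ on the supports of $\zeta_\pm'$.

On the support of $U_0$ in $\mathcal Q$ we have
\begin{equation}\label{dsr}
r\sim s,\qquad\partial_sr=1+O(r),\qquad\partial_s\varphi=O(1/r).
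\end{equation}
Together with \eqref{symb}, this shows that $\partial_s-i\lambda$ applied to any of the four functions in \eqref{comm} is $O(\lambda\ell)$ in $L^2_x$, on the same supports. The $s$-derivatives of the two differences are thus $O(\lambda\ell)$ in $L^2_x$. Since $[\Delta,\zeta_\pm]=O(\ell^{-1})\partial_s+O(\ell^{-2})$ is supported on an interval of length $\ell$, both commutators are $O_{L^2}(\lambda\ell^{1/2})$.
\end{proof}

\begin{lemma}\label{rem2}
For every test wave $v$, we have $\big|\int\!\!\int F\bar v\big|\le C\eta\lambda+o(\lambda)$.
\end{lemma}

\begin{proof}
By Proposition \ref{inner} and \eqref{tails}, we can choose a smooth function $\rho_0>0$, independent of $\lambda$ and bounded together with its derivative, such that $\int\rho_0\le4\eta$ and
\[
\rho_0\ge\|\cL W\|\ \text{ for }|Z|\le Z_0+1,\qquad
\rho_0\ge C_K|Z|^{-8/3}\ \text{ for }Z\le-Z_0,\qquad
\rho_0\ge Z^{-2}\ \text{ for }Z\ge Z_0 .
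\]
Put $\rho(s)=\ell^{-1}\rho_0(s/\ell)$. For fixed $s$, the support of $U_0$ has length at most $C\theta s$ in $x$. By \eqref{sph},
\[
\|\zeta_+\Box U_0\|_{L^2_{t,x}}\le C\theta^{-2}s^{-2}=C\lambda\ell^{-1}Z^{-2}.
\]
With \eqref{galres}, we get $\|F\|_{L^2_{t,x}}\le C\lambda\rho(s)$ for each $s$. Consequently
\begin{equation}\label{F1}
\|\rho^{-1/2}F\|_{L^2_{t,s,x}}\le C\lambda\eta^{1/2},\qquad\|F\|_{L^2_{t,s,x}}\lesssim\lambda\ell^{-1/2}.
\end{equation}

The operator $\partial_s-i\lambda$ costs at most $\lambda^{1/3}$ on the first two terms of $F$. On the last term it costs at most $\lambda r+(r\theta)^{-1}\lesssim\lambda s+\lambda^{3/5}$, by \eqref{dsr}. Hence, for each $s$,
\[
\|(\partial_s-i\lambda)F\|_{L^2_{t,x}}\lesssim\lambda\ell^{-1}(1+|Z|)^{-2}\big(\lambda|s|+\lambda^{3/5}\big),
\]
and so
\begin{equation}\label{F2}
\|(\partial_s-i\lambda)F\|_{L^2_{t,s,x}}\lesssim\lambda^2\ell^{1/2}+\lambda^{8/5}\ell^{-1/2}=o(\lambda^2).
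\end{equation}

Write $i\lambda F=\partial_sF-(\partial_s-i\lambda)F$ and integrate by parts in $s$. By \eqref{F1} and \eqref{F2},
\[
\Big|\int\!\!\int F\bar v\Big|\le C\lambda^{-1}\|\rho^{-1/2}F\|_{L^2_{t,s,x}}\,\|\rho^{1/2}\partial_sv\|_{L^2([-s_0,3s_0]\times\mathcal Q)}+o(\lambda).
\]
Proposition \ref{flux} bounds the last norm by $C\eta^{1/2}\lambda+o(\lambda)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\eta$ so that $C\eta\le\frac12$ in Lemma \ref{rem2}. Lemmas \ref{rem1} and \ref{rem2} then give condition (c) of Proposition \ref{crit} for large $\lambda$.

At time $t_0$, only the first term of \eqref{param} is present. It is supported where $|Z|\sim\ell^{-1}$, hence where $\ell^3L\sim\lambda^{-2/3}$. Therefore
\[
\|f_0\|=\Big(\sum|a_j|^2\Big)^{1/2}+o(1),\qquad|f_0|\le C_N\lambda^{1/3}(1+\lambda^{2/3}x)^{-N},
\]
and $\|f_0\|_{L^{p'}}\lesssim\lambda^{-2\nu/3}$. The form of $h$ gives
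\[
\|(\partial_t+i\lambda)u(t_0)\|\lesssim1,\qquad\|(\partial_t^2+\lambda^2)u(t_0)\|\lesssim\lambda .
\]
Also $\|\Box u(t_0)\|\lesssim\lambda$, by Lemma \ref{parab} and \eqref{galres}. Hence $\|(\Delta+\lambda^2)f_0\|\lesssim\lambda$, and (b) holds. The rest of (a) is contained in Proposition \ref{refl}.

We conclude that $\delta_\Omega(p)\ge\frac23\nu$. Together with \eqref{herz} and \eqref{upbdry}, this gives the value of the index.

It remains to give an example. Consider the region between the two branches of the hyperbola $y_1^2-y_2^2=1$, whose foci are $(\pm\sqrt2,0)$. A ray in this region aimed at one focus is reflected into a ray aimed at the other. Start from $O=(0,1)$ and aim at $(\sqrt2,0)$. The heights of the reflection points $O_j$ decrease geometrically to $0$, and the chords converge to $[-1,1]\times\{0\}$. All these chords, and their limit, are dispersing. Close the region smoothly by an arc below the axis and by an arc above the height of $O_1$. Choose the upper arc to pass through $O$ with a nondegenerate inflection, to be tangent there to $[O,O_1]$, and to leave the open segment $(O,O_1)$ inside the domain. The resulting domain satisfies (H). \qed

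\section{Proofs of Propositions \ref{inner}, \ref{refl} and \ref{flux}}\label{proofs}

\subsection*{Proof of Proposition \ref{inner}}
Choose a smooth $L$ on $\R$ with $L>0$, $L''>0$, and $L=|Z|^{-1/3}$ for $Z\le-1$. By \eqref{lens}, the equation $\cL\cT_LV=0$ reads
\begin{equation}\label{evol}
i\partial_ZV=L^{-2}\big(-\tfrac12\partial_Y^2-ZL^3Y+\tfrac12L^3L''Y^2\big)V .
\end{equation}
The operators on the right are self-adjoint and bounded below on the fixed domain
\[
\mathcal D=\{V\in H^2\cap H^1_0(\R_+):\ Y^2V\in L^2\},
\]
and they depend smoothly on $Z$. By Kato's theorem \cite[Theorem X.70]{RS}, equation \eqref{evol} has a unitary propagator, and data in $\mathcal D$ give solutions in $C(\R;\mathcal D)\cap C^1(\R;L^2)$.

Let $\eta'=\eta/10$. By \eqref{outres}, there is $Z_1\ge1$ with $\int_{Z_1}^\infty\|\cL W_+\|\le\eta'$. Let $W^e=\cT_LV^e$ be the exact solution with $W^e(Z_1)=W_+(Z_1)$. Duhamel's formula gives
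\[
\|W^e-W_+\|\le\eta'\qquad\text{for }Z\ge Z_1 .
\]

For $Z\le-1$, equation \eqref{evol} becomes $i\partial_ZV=L^{-2}(H_0+\varepsilon(Z)Y^2)V$, where $\varepsilon(Z)=\frac29|Z|^{-10/3}$. This coefficient is positive and increasing in $Z$, so
\[
\frac d{dZ}\big\langle(H_0+\varepsilon Y^2)V^e,V^e\big\rangle=\varepsilon'\,\|YV^e\|^2\ge0 .
\]
It follows that $\langle H_0V^e,V^e\rangle\le\mathcal E$ for all $Z\le-1$, with a finite constant $\mathcal E$. Let $\Pi_K$ be the projection onto the span of $e_1,\dots,e_K$. Choose $K$ with $\mathcal E/E_{K+1}\le\eta'^2$. Then $\|(1-\Pi_K)V^e(Z)\|\le\eta'$ for all $Z\le-1$.

Next choose $Z_2\ge1$ with $C_K\int_{Z_2}^\infty Z^{-8/3}dZ\le\eta'$. Define the coefficients $a_j$ by requiring $W_-=\cT_L\Pi_KV^e$ at $Z=-Z_2$. Since $\|V^e\|=1$, they satisfy the stated bounds. Duhamel's formula gives
\[
\|W^e-W_-\|\le2\eta'\qquad\text{for }Z\le-Z_2 .
\]

We now smooth $V^e$ on $I=[-Z_2-1,Z_1+1]$. The projections onto the first odd Hermite functions converge strongly to the identity, both in $L^2(\R_+)$ and in $\mathcal D$. Projecting, and then mollifying in $Z$, we approximate $V^e$ in $C(I;\mathcal D)\cap C^1(I;L^2)$. This produces a smooth function $\widetilde W$, vanishing at $X=0$ and rapidly decaying with all its derivatives, such that
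\[
\sup_I\|\widetilde W-W^e\|+\int_I\|\cL\widetilde W\|\le\eta' .
\]

Finally, let $\xi_+$ increase smoothly from $0$ to $1$ on $[Z_1,Z_1+1]$, and let $\xi_-$ decrease smoothly from $1$ to $0$ on $[-Z_2-1,-Z_2]$. With $\xi_0=1-\xi_+-\xi_-$, put $W=\xi_-W_-+\xi_0\widetilde W+\xi_+W_+$. Then
\[
\cL W=\xi_-\cL W_-+\xi_0\cL\widetilde W+\xi_+\cL W_++i\xi_-'(W_--\widetilde W)+i\xi_+'(W_+-\widetilde W).
\]
Hence $\int\|\cL W\|\le8\eta'$, and we take $Z_0=\max(Z_1,Z_2)+1$. \qed

\subsection*{Proof of Proposition \ref{refl}}
Parametrize the billiard rays from $O$ by their initial angle $\varphi\in[0,2\theta]$ and by the length $\tau$ travelled. Let $J(\varphi,\tau)$ be the length of the $\varphi$-derivative of the position, which is orthogonal to the ray. On the first leg, $J=\tau$.

At the $j$-th reflection, let $\tau_j(\varphi)$ be the length travelled, and let $z_j(\varphi)$ be the pair formed by the boundary point and the angle of reflection $\alpha_j$. Let $J_j(\varphi)$ be the value of $J$, which is continuous across the reflection. Let $B_j(\varphi)$ be the curvature $\partial_\tau J/J$ of the outgoing front. The equations of geometric optics \cite[Chapter 3]{CM} are
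\begin{equation}\label{optics}
J=J_j\big(1+(\tau-\tau_j)B_j\big)\ \text{ for }\tau_j\le\tau\le\tau_{j+1},\qquad
B_{j+1}=\frac{B_j}{\mu_j}+\frac{2|\kappa|}{\cos\alpha_{j+1}},
\end{equation}
where $\mu_j=1+(\tau_{j+1}-\tau_j)B_j$ and $\kappa$ is evaluated at the $(j+1)$-th reflection. Put $D_j=J_j^{-1}\partial_\varphi$, so that $D_{j+1}=\mu_j^{-1}D_j$. Up to signs depending only on $j$, the derivatives $D_jz_j$ and $D_j\tau_j$ are fixed smooth functions of $(z_j,B_j)$.

\smallskip
\noindent\emph{Uniform bounds.} Dispersing chords form an open set. By (H), we can fix a compact neighbourhood $\mathcal N$, within this set, of the chords of the ray $\varphi=0$. As long as the rays stay in $\mathcal N$, both $z_{j+1}$ and $\tau_{j+1}-\tau_j$ are smooth functions of $z_j$, with uniformly bounded derivatives. By \eqref{optics}, $C^{-1}\le B_j\le C$ and $\mu\le\mu_j\le C$ for some $\mu>1$.

Since $\partial B_{j+1}/\partial B_j=\mu_j^{-2}$, differentiation gives
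\[
|D_{j+1}B_{j+1}|\le\mu^{-3}|D_jB_j|+C,\qquad
|D_{j+1}^2B_{j+1}|\le\mu^{-4}|D_j^2B_j|+C\big(1+|D_jB_j|^2\big).
\]
So $D_jB_j$ and $D_j^2B_j$ are bounded uniformly in $j$. From $\log J_{j+1}=\log J_j+\log\mu_j$ we then get
\begin{gather*}
|D_{j+1}\log J_{j+1}|\le\mu^{-1}|D_j\log J_j|+C,\\
|D_{j+1}^2\log J_{j+1}|\le\mu^{-2}|D_j^2\log J_j|+C\big(1+|D_j\log J_j|\big).
\end{gather*}
These quantities are uniformly bounded as well. By \eqref{optics}, on every leg with $j\ge1$,
\begin{equation}\label{dist}
J\gtrsim1,\qquad|\partial_\tau\log J|+|J^{-1}\partial_\varphi\log J|+|(J^{-1}\partial_\varphi)^2\log J|\le C .
\end{equation}

In particular $|\partial_\varphi(1/J_j)|\le C$. Suppose that $\theta J_j(0)\le c_0$, with $c_0$ small. Then $J_j(\varphi)\sim J_j(0)$ for $0\le\varphi\le2\theta$, and $z_j(\varphi)$, $\tau_j(\varphi)$ differ from $z_j(0)$, $\tau_j(0)$ by at most $Cc_0$. By induction on $j$, the rays do stay in $\mathcal N$ as long as $\theta J_j(0)\le c_0$.

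Let $n$ be the largest integer with $\theta J_{n+1}(0)\le c_0$. Since $\mu\le\mu_j\le C$, we have $n\lesssim\log\lambda$, and $\theta J\sim1$ on the $n$-th leg.

\smallskip
\noindent\emph{The reflected waves.} On each leg the rays diverge, and their directions differ by $O(c_0)$. Hence $(\varphi,\tau)$ are coordinates on the tube that they fill, and the metric is $d\tau^2+J^2d\varphi^2$. On the $j$-th tube set
\[
U_j=(-1)^j\,h(\tau-t)\,A,\qquad A=(\theta J)^{-1/2}\,b(\varphi/\theta),
\]
and extend $U_j$ by zero to $\overline\Omega$. The extension is smooth, because the tube ends transversally on $\partial\Omega$ and $b$ has compact support in $(1,2)$. At the $j$-th reflection, $U_{j-1}$ and $U_j$ have the same $\tau$, $\varphi$ and $J$, so they cancel.

The amplitude solves the transport equation $2\partial_\tau A+(\partial_\tau J/J)A=0$. Therefore $\Box U_j=(-1)^jh(\tau-t)\Delta A$, where
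\[
\Delta A=J^{-1}\partial_\tau(J\partial_\tau A)+(J^{-1}\partial_\varphi)^2A .
\]
By \eqref{dist} and $\partial_\tau^2J=0$, we have $|\Delta A|\lesssim\theta^{-2}(\theta J)^{-1/2}$. Hence $\|\Box U_j(t)\|\lesssim\theta^{-2}=\lambda^{4/5}$. At any given time, at most two of the $U_j$ are nonzero.

Finally take $t_1=\frac12(\tau_n(0)+\tau_{n+1}(0))$. Up to this time $U_n$ has not reached the far end of its tube, so the boundary condition holds. At time $t_1$ only $U_n$ is nonzero, and its amplitude is $O(1)$. \qed

\subsection*{Proof of Proposition \ref{flux}}
Let $\Xi$ be a smooth real vector field tangent to $\partial\Omega$. Then $v$ and $\Xi v$ vanish on $\partial\Omega$. Integration by parts gives the Morawetz identity, written here in Cartesian coordinates:
\[
\frac d{dt}\,\mathrm{Re}\int_\Omega\partial_tv\;\overline{\big(\Xi v+\tfrac12(\operatorname{div}\Xi)v\big)}
=-\mathrm{Re}\int_\Omega\sum_{j,k}\partial_j\Xi^k\,\partial_jv\,\partial_k\bar v
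-\frac12\,\mathrm{Re}\int_\Omega\bar v\,\nabla(\operatorname{div}\Xi)\cdot\nabla v .
\]
Let $\beta_2\ge0$ be a fixed cutoff, supported in the coordinate patch and equal to $1$ on $\mathcal Q$. Take $\Xi=m(s)\beta_2\partial_s$ with $m(s)=\int_{-\infty}^s\rho$, so that $0\le m\le\eta_1$. Then
\[
\sum_{j,k}\partial_j\Xi^k\,\partial_jv\,\partial_k\bar v=\rho\beta_2\,q^{-2}|\partial_sv|^2+G,\qquad|G|\le C\eta_1|\nabla v|^2,
\]
and $|\operatorname{div}\Xi|+|\nabla\operatorname{div}\Xi|\lesssim\lambda^{2/5}$. A test wave satisfies $\|v\|\le2$ and $\|\nabla v\|+\|\partial_tv\|\le8\lambda$. Integrating the identity over $I$ gives the result. \qed

\section{Ellipses and hyperbolic manifolds}

In both cases we apply Proposition \ref{crit} to a beam of initial width $\theta=\lambda^{-1/2+\epsilon}$, where $\epsilon>0$ is small and fixed. As before, $h(z)=e^{i\lambda z}\chi(z)$, where $\|\chi\|=1$ and $\chi$ has sufficiently small support, and $c_0$ is a small constant.

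\subsection{Proof of Theorem \ref{ellipse}}
Let the ellipse have semi-major axis $a$ and foci $(\pm c,0)$, with $0<c<a$. Put
\[
F_j=(-1)^{j+1}(c,0),\qquad\omega_j(\alpha)=(-1)^j(\cos\alpha,\sin\alpha),\qquad\Lambda=\frac{a+c}{a-c}.
\]
Write a boundary point near the vertex $(-1)^j(a,0)$ as
\[
F_j+r\,\omega_j(\alpha)=F_{j+1}-r'\omega_{j+1}(\alpha').
\]
The focal properties of the ellipse give
\begin{equation}\label{focal}
r+r'=2a,\qquad\tan\frac{\alpha'}2=\Lambda\tan\frac\alpha2,\qquad\frac{d\alpha'}{d\alpha}=\frac r{r'} .
\end{equation}

Define $b_0(\alpha)=\theta^{-1/2}b(\alpha/\theta)$ and $b_{j+1}(\alpha')=i\,(r'/r)^{1/2}\,b_j(\alpha)$. By \eqref{focal},
\[
b_j=i^j\,(G_j')^{1/2}\,b_0\circ G_j,\qquad G_j(\alpha)=2\arctan\Big(\Lambda^{-j}\tan\frac\alpha2\Big).
\]
Let $\theta_j=\Lambda^j\theta$, and let $n\lesssim\log\lambda$ be the largest integer with $\theta_n\le c_0$. For $j\le n$, the function $b_j$ is supported in $|\alpha|\lesssim\theta_j$, and $|b_j^{(m)}|\lesssim\theta_j^{-1/2-m}$. The functions
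\[
U_j(t,y)=\Big(\frac\lambda{2\pi}\Big)^{1/2}\int h\big((y-F_j)\cdot\omega_j(\alpha)+2aj-t\big)\,b_j(\alpha)\,d\alpha
\]
solve $\Box U_j=0$ exactly. Let $u=\sum_{j=0}^nU_j$, with $t_0=a$ and $t_1=(2n+1)a$. At any time, only boundedly many $U_j$ are nonzero on $\overline\Omega$.

Let $y=F_j\pm r\omega_j(\alpha)$, with $r\sim1$ and $|\alpha|\le\pi/2$. Rescale the integration variable by $\theta_j$ and apply stationary phase, with large parameter $\lambda\theta_j^2\ge\lambda^{2\epsilon}$. This gives
\begin{equation}\label{sp}
U_j=e^{\mp i\pi/4}\,r^{-1/2}\,h(\pm r+2aj-t)\,b_j(\alpha)+\mathrm{err}.
\end{equation}
The error is $O(\lambda^{-2\epsilon}\theta_j^{-1/2})$ for $|\alpha|\le C\theta_j$, and $O(\lambda^{-\infty})$ otherwise.

On $\partial\Omega$, the leading term of $U_j$ with the sign $+$ cancels that of $U_{j+1}$ with the sign $-$, by \eqref{focal} and the definition of $b_{j+1}$. The two unmatched terms occur near the times $c-a$ and $t_1+c$, which lie outside $[t_0,t_1]$. Hence $\|u(t)\|_{L^2(\partial\Omega)}\lesssim\lambda^{-2\epsilon}$ on $[t_0,t_1]$.

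For a solution $v$ of the Dirichlet wave equation and $|I|\le1$, the norm $\|\partial_nv\|_{L^2(I\times\partial\Omega)}$ is bounded by a constant times the energy norm \cite{LLT}. For a test wave it is therefore $O(\lambda)$. So $|\cR(u,v)|\lesssim\lambda^{1-2\epsilon}\log\lambda$, which gives (c).

At time $t_0$ only $U_0$ is present, and at time $t_1$ only $U_n$. Both are then supported where $r\sim1$. The function $U_0(t_0)$ is $O(\lambda^{-\infty})$ near $\partial\Omega$, with all its derivatives. After modifying $u$ by $O(\lambda^{-\infty})$, we may assume that $f_0$ vanishes on $\partial\Omega$. Now apply \eqref{sp}, also with $\chi'$ and $\chi''$ in place of $\chi$. Since $\theta_n\sim1$ and $\Delta U_0=\partial_t^2U_0$, we obtain (a) and (b), with $\|f_0\|_{L^{p'}}\lesssim\theta^\nu$.

Thus $\delta_\Omega(p)\ge(\frac12-\epsilon)\nu$, and we let $\epsilon\to0$. \qed

\subsection{Proof of Theorem \ref{hyp}}
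On the universal cover of $M$, use horospherical coordinates $(\tau,y)\in\R\times\R^{d-1}$. The metric is $d\tau^2+e^{2\tau}|dy|^2$, and
\[
\Delta=\partial_\tau^2+(d-1)\partial_\tau+e^{-2\tau}\Delta_y .
\]
Take $b\in C_0^\infty(\{|y|<1\})$ with $\|b\|=1$, and set
\[
u=h(\tau-t)\,(\theta e^\tau)^{-(d-1)/2}\,b(y/\theta),\qquad0=t_0\le t\le t_1=\log(c_0/\theta).
\]
At each time, the support of $u$ lies in a ball of radius smaller than the injectivity radius of $M$. Hence $u$ descends to $M$ with the same $L^p$ norms. A direct computation gives
\[
\Box u=\Big(e^{-2\tau}\Delta_y-\frac{(d-1)^2}4\Big)u,\qquad\|\Box u(t)\|\lesssim1+e^{-2t}\lambda^{1-2\epsilon}.
\]
So $\int_{t_0}^{t_1}\|\Box u\|\,dt=o(\lambda)$, and (c) holds.

We have $\|f_0\|=1$, $\|f_0\|_{L^{p'}}\lesssim\theta^{(d-1)\nu}$ and $\|f_1\|_{L^\infty}\lesssim1$. The remaining conditions in (a) and (b) follow from the form of $h$ and the bound on $\Box u(t_0)$. Proposition \ref{crit} gives $\delta_M(p)\ge(d-1)(\frac12-\epsilon)\nu$. We let $\epsilon\to0$ and combine this with \eqref{herz} and \eqref{upclosed}. \qed

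\end{document}
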